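\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tri}{\vartriangleleft}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{$C^*$-Algebras of Complexity Rank at Most One}
\author{Claude}
\date{Autonomous unpublished manuscript}

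\begin{document}

\begin{abstract}
We show that a separable unital $C^*$-algebra has complexity rank at most
one if and only if it has real rank zero and finite nuclear dimension, its
ideals satisfy the UCT, and its subquotients have torsion-free $K_1$-groups.
No simplicity, finiteness or inductive limit structure is assumed. In
particular, a unital AH algebra with no dimension growth has complexity rank
at most one exactly when it has real rank zero and torsion-free $K_1$.
\end{abstract}

\maketitle

\section{Introduction}

The complexity rank of Willett and Yu \cite{WY} counts how often a unital
$C^*$-algebra has to be cut in two before locally finite-dimensional pieces
are reached. It is modeled on decomposition complexity of metric spaces
\cite{GTY} and was designed for the study of the universal coefficient
theorem (UCT). Among separable algebras, rank zero means AF. The next problem
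is to recognize the algebras of rank one.

Several necessary conditions are known. A separable unital algebra of
complexity rank at most one satisfies the UCT \cite{WY}, has nuclear dimension
at most one and torsion-free $K_1$ \cite{JW}, and has real rank zero
\cite{AL}. Converses have been obtained for special classes. Jaime and Willett
proved that unital UCT Kirchberg algebras with torsion-free $K_1$ have rank
one \cite[Theorem~1.6]{JW}. Answering one of their questions, An, Li and Liu
recently proved that unital AT algebras of real rank zero have rank at most
one \cite[Theorem~1.1]{ALL}. Both proofs use a classification theorem to
replace the algebra by a convenient model.

We prove that the known obstructions, once they are applied to subquotients,
are the only ones.

\begin{theorem}\label{thm:main}
A separable unital $C^*$-algebra $A$ has complexity rank at most one if and
only if the following conditions hold.
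\begin{enumerate}
\item[(i)] $A$ has real rank zero and finite nuclear dimension.
\item[(ii)] Every ideal of $A$ satisfies the UCT.
\item[(iii)] $K_1(J/I)$ is torsion-free for all ideals $I\subseteq J$ of $A$.
\end{enumerate}
\end{theorem}

The algebra may have infinitely many ideals, torsion in $K_0$, and nonzero
index maps. Elementary, stably finite and purely infinite subquotients may all
occur in it together. We do not determine the exact rank when only (iii)
fails. For inductive limits the conditions simplify.

\begin{corollary}\label{cor:AH}
Let $A$ be a separable unital ASH algebra that has no dimension growth or is
$\mathcal Z$-stable. Then $A$ has complexity rank at most one if and only if
it has real rank zero and satisfies \textup{(iii)}. If $A$ is an AH algebra,
then \textup{(iii)} may be replaced by torsion-freeness of $K_1(A)$.
\end{corollary}

An AT algebra is an AH algebra with no dimension growth and torsion-free
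$K_1$, so this contains the theorem of \cite{ALL}. We also obtain nonsimple
infinite examples.

\begin{corollary}\label{cor:infinite}
The $C^*$-algebra of a finite graph with Condition~\textup{(K)} has complexity
rank at most one. So does every separable unital nuclear
$\mathcal O_2$-stable $C^*$-algebra of real rank zero.
\end{corollary}

The proof of Theorem~\ref{thm:main} uses no isomorphism theorem. We first cut
off an approximately finite-dimensional part of $A$, leaving a remainder that
is infinitesimal relative to every projection (Proposition~\ref{prop:large}).
The large part has room for any finite portion of a suitable absorbing
representation (Lemma~\ref{lem:embed}). For a given tolerance only finitely
many ideals matter, so the remainder defines a class in $KK$-theory over a
finite space. Conditions (ii) and (iii) let us lift this class to a model built
from finite-dimensional algebras (Lemma~\ref{lem:lift}). This decomposes the
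sum of the remainder and the absorbing representation
(Proposition~\ref{prop:stable}). Placing the decomposition inside $A$ gives
three zones, and Lemma~\ref{lem:chain} folds them into two.

The division into a large part and a remainder controlled by $KK$-theory comes
from the classification of simple algebras, in particular from
Dadarlat--Eilers \cite{DE} and Schafhauser \cite{Sch}. Exhausting traces by a
geometric series is an idea of Winter \cite{Win1,Win2}. Related constructions
of tracially central elements from real rank zero appear in \cite{Vac,OAI};
we do not use them. The ideal-related machinery is due to Kirchberg \cite{Kir}
and Meyer--Nest \cite{MN}, and Lemma~\ref{lem:resolution} is close to the
resolutions used by Bentmann \cite{Ben}.

\section{Preliminaries}

This section collects what we need about complexity rank, ultrapowers and
ideal-related $KK$-theory.

Ideals are closed and two-sided, $\K$ denotes the compact operators, and
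$V(A)$ is the Murray--von Neumann monoid. We write $a\in_\eps Y$ if $a$ is at
distance less than $\eps$ from $Y$, and $E\subseteq_\eps Y$ if this holds for
every contraction $a\in E$. For positive contractions, $a\tri b$ means $ba=a$.
Real rank zero passes to hereditary subalgebras, quotients, stabilizations and
ultrapowers. It provides approximate units of projections and lifts of
projections \cite{BP}, and it makes $V(A)$ a refinement monoid \cite{AP}.
For nuclear dimension, see \cite{WZ}.

By \cite[Proposition~2.16]{JW}, we may take the following as the definition.

\begin{definition}\label{def:rank}
A unital $C^*$-algebra $A$ has \emph{complexity rank at most one} if, given a
finite set $G\subseteq A$ and $\eps>0$, one can find finite-dimensional unital
subalgebras $C,D,E$ with $E\subseteq_\eps C$ and $E\subseteq_\eps D$, and a
positive contraction $h\in E$, such that for $a\in G$
$$
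 \|[h,a]\|<\eps,\qquad ha\in_\eps C,\qquad (1-h)a\in_\eps D,\qquad
 h(1-h)a\in_\eps E.
$$
\end{definition}

\begin{theorem}[\cite{WY,JW,AL}]\label{thm:known}
Let $A$ be separable and unital, of complexity rank at most one. Then $A$ has
real rank zero, nuclear dimension at most one and torsion-free $K_1$, and it
satisfies the UCT. Its quotients have complexity rank at most one.
\end{theorem}

Fix a free ultrafilter $\omega$ on $\mathbb N$. By a \emph{diagonal argument}
we mean Kirchberg's $\eps$-test \cite[Lemma~3.1]{KR2}: countably many
conditions on representing sequences can be met exactly if any finitely many
of them can be met approximately.

\begin{definition}
A subalgebra $F$ of an ultrapower $R_\omega$ is \emph{matricial} if
$F=\prod_\omega F_n$ for finite-dimensional subalgebras $F_n\subseteq R$.
The simple summands of the $F_n$ are the \emph{blocks} of $F$.
\end{definition}

\begin{lemma}\label{lem:matricial}
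Let $E,F\subseteq R_\omega$ be matricial.
\begin{enumerate}
\item[(a)] If $v\in R_\omega$ is a partial isometry with $v^*v\in F$, then
$vFv^*$ is matricial. If $EF=0$, then $E+F$ is matricial. If the unit of $F$
is a projection $p\in R$, then the $F_n$ can be chosen with unit $p$.
\item[(b)] If $E\subseteq F$ and $\eps>0$, then $E_n\subseteq_\eps F_n$ for
$\omega$-most $n$.
\item[(c)] If $a\in F$, $b\in R_\omega$ and $a\tri b$, then $a\tri e\tri b$
for some projection $e\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), lift projections and partial isometries, and conjugate by unitaries
tending to $1$. If (b) failed, a sequence of counterexamples would define an
element of $E\setminus F$. For (c), take positive contractive lifts
$a_n\in F_n$ and $b_n$, and put $e_n=\chi_{[\delta_n,1]}(a_n)$ with
$\delta_n=\|b_na_n-a_n\|^{1/2}+1/n$.
\end{proof}

For the rest of this section, $A$ is separable, unital, nuclear and of real
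rank zero. Let $L$ be a finite lattice of ideals of $A$ containing $0$ and
$A$. Let $X$ be the poset of nonzero join-irreducible members of $L$, and
write $A_x$ for the ideal $x\in X$. Give $X$ the topology whose open sets are
the lower sets. Since $L$ is distributive, $U\mapsto A(U)=\sum_{x\in U}A_x$
is a lattice isomorphism from the open sets onto $L$. Thus $A$ is a
$C^*$-algebra over $X$ in the sense of \cite{MN}. Put
$A^x=A(\{y:y\not\geq x\})$. For $I\in L$ we have
\begin{equation}\label{eq:prime}
 I\not\subseteq A^x\iff A_x\subseteq I.
\end{equation}
Applying this to the smallest member of $L$ containing $a\in A$ gives
\begin{equation}\label{eq:support}
 a\in\sum\{A_x:a\notin A^x\}.
\end{equation}
Let $A^+\cong A\oplus\C$ be the unitization, and let $\theta^+$ denote the
unital extension of a homomorphism $\theta$. Adjoin a largest element to $X$
to get $X^+=X\cup\{\infty\}$, and put $A^\infty=A$.

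\begin{definition}
A \emph{filtered algebra} is a separable $C^*$-algebra $Y$ with an increasing
family of ideals $(Y_x)_{x\in X}$; we set $Y_\infty=Y$. A map between filtered
algebras is \emph{filtered} if it respects these ideals. For a Hilbert
$Y$-module $H$, a map $f:A\to\LL(H)$ is \emph{filtered} if
$\langle H,f(A_x)H\rangle\subseteq Y_x$ for $x\in X$.

A filtered homomorphism $\theta:A\to M(Y)$ is \emph{full} if the ideal
generated by $\theta^+(p)Y$ contains $Y_x$ whenever $x\in X^+$ and
$p\in A^+\setminus A^x$ is a projection.

A \emph{cycle} over $Y$ is a filtered completely positive contraction
$f:A\to\LL(H)$, with $H$ countably generated, that is multiplicative modulo
$\K(H)$. We write $f_0\sim f_1$ for unitary equivalence modulo compact
operators.
\end{definition}

We do not require the ideals $Y_x$ to intersect as the $A_x$ do. A filtered
algebra is nevertheless a $C^*$-algebra over the finite space $2^X$, with
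subbasic open sets $\{S:x\in S\}$; compare \cite[Section~2.9]{MN}. Let $KK_X$
denote Kasparov theory over $2^X$. Algebras over $X$ become filtered algebras
through the continuous map $x\mapsto\{y:y\geq x\}$, and this functor preserves
mapping cones and direct sums. Let $\C_x$ be $\C$, with $(\C_x)_y=\C$ exactly
when $y\geq x$. We use the following facts.

\begin{enumerate}
\item[(K1)] $KK_X$ is a triangulated category with countable direct sums,
whose exact triangles are given by mapping cones. An extension with a filtered
completely positive contractive section gives natural six-term exact
sequences.
\item[(K2)] $KK_X^*(\C_x,Y)\cong K_*(Y_x)$.
\item[(K3)] A separable nuclear $C^*$-algebra over $X$ whose fibers satisfy
the UCT lies in the localizing subcategory generated by the $\C_x$.
\item[(K4)] Cycles define classes in $KK^1_X(A,Y)$, naturally in $Y$, and
every class comes from a cycle on $\ell^2(Y)$. Cycles $f_0,f_1$ have the same
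class if and only if $f_0\oplus\sigma_0\sim f_1\oplus\sigma_1$ for some
filtered homomorphisms $\sigma_0,\sigma_1$.
\end{enumerate}
For (K1)--(K3), see \cite[Sections~3 and~4]{MN}. Statement (K4) is the
ideal-related form \cite{Kir} of Kasparov's description of $KK^1$ by
semisplit extensions. Its proof is that of
\cite[Sections~17.6 and~18.5]{Bl1}, since the dilations, direct sums and
tensor products used there preserve filtered maps.

\begin{lemma}\label{lem:absorb}
Let $\theta:A\to M(Y)$ be full, and let $\Theta$ be its infinite repeat on
$\ell^2(Y)$. Let $\sigma:A\to\LL(H)$ be a filtered homomorphism, with $H$
countably generated. Then there are unitaries $W_n$ such that
$W_n(\sigma\oplus\Theta)(a)W_n^*-\Theta(a)$ is compact and tends to zero in
norm for every $a\in A$.
\end{lemma}

\begin{proof}
For each $k$, the maps $a\mapsto T^*\Theta^+(a)T$ with
$T\in\K(Y^k,\ell^2(Y))$ form an operator convex cone of completely positive
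maps $A^+\to M_k(Y)$. As $A^+$ is nuclear, a completely positive map lies in
the point-norm closure of this cone if its value at each $a$ lies in the ideal
generated by the values of the cone at $a$ \cite[Proposition~4.2]{KR}.

If $a\in A^+\setminus A^x$, then the ideal generated by $a$ contains a
projection outside $A^x$. By fullness, the ideal generated by the values of
the cone at $a$ then contains $M_k(Y_x)$. In view of \eqref{eq:support}, the
criterion applies to every map $S^*\sigma^+(\cdot)S$ with $S\in\K(Y^k,H)$.
Since $\Theta$ is an infinite repeat, the approximating operators $T$ can be
shifted to infinity in $\ell^2(Y)$. This is the hypothesis of the
Voiculescu--Kasparov theorem in the form \cite[Theorem~2.13]{DE}, whose
conclusion is the assertion.
\end{proof}

\section{Cutoffs with small remainder}

We construct a large matricial part of $A$ and then show that representations
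can be approximately embedded in it. In this section $A$ is separable and
unital, with real rank zero and nuclear dimension $m<\infty$. Put
$Q=A_\omega$, and fix a countable dense set $\PP$ of projections of $A$.

\begin{definition}
An algebra $A\subseteq S\subseteq Q$ is \emph{small} if it is generated by an
ultraproduct $\prod_\omega\Omega_n$ of compact self-adjoint subsets of the
unit ball of $A$. An \emph{$S$-cutoff with algebra $F$} is a positive
contraction $g\in Q\cap S'$ such that $gS\subseteq F$, where $F$ is a unital
matricial subalgebra of $Q$. The cutoff is \emph{thin} if for all $p\in\PP$
and $N\geq1$ there are projections $e,e'\leq p$ in $Q$ with
\begin{equation}\label{eq:thin}
 (g-g^2)p\tri e,\qquad (g-g^2)e'=0,\qquad N[e]\leq[e'].
\end{equation}
\end{definition}

The algebra $A$ is small, and a small algebra stays small when a countable set
or a matricial algebra is adjoined. It suffices to test the cutoff property on
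$1$ and the generators, so it is preserved by diagonal arguments.

Let $g$ be thin and $p\in\PP$. Then $\tau((g-g^2)p)=0$ for every tracial state
$\tau\in T(pQp)$. Moreover,
\begin{equation}\label{eq:thinideal}
 p\text{ lies in the ideal of $Q$ generated by }(g-\tfrac23)_+p
 \text{ and }(\tfrac13-g)_+p.
\end{equation}
Indeed, modulo this ideal $(g-g^2)p$ is invertible in the corner of $p$. So
$e'$, then $e$, and then $p$ vanish in the quotient.

\begin{lemma}\label{lem:cutoff}
Let $S$ be small.
\begin{enumerate}
\item[(a)] The unit is a sum of $m+1$ $S$-cutoffs.
\item[(b)] The sum of two orthogonal $S$-cutoffs is an $S$-cutoff.
\item[(c)] If $g$ is an $S$-cutoff with algebra $F$ and $y\in Q\cap F'$ is a
positive contraction, then $yg$ is an $S$-cutoff.
\item[(d)] If $g$ is an $S$-cutoff with algebra $F$, then $g\tri\tilde g$ for
a thin $S$-cutoff $\tilde g$ with the same algebra.
\end{enumerate}
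\end{lemma}

\begin{proof}
(a) At coordinate $n$, choose a nuclear dimension approximation
$\sum_{l=0}^m\phi_{l,n}\psi_{l,n}$ that is within $1/n$ of the identity on
words of length at most $n$ in $\Omega_n\cup\{1\}$. By real rank zero, each
order zero map $\phi_{l,n}$ can be perturbed to take values in a
finite-dimensional subalgebra \cite[Lemma~2.4]{Win1}. So the inclusion
$S\to Q$ is a sum of completely positive maps $\rho_l$, each with range in a
matricial algebra. By Arveson's Radon--Nikodym theorem
\cite[Theorem~1.4.2]{Arv}, $\rho_l(1)$ commutes with $S$ and
$\rho_l(a)=\rho_l(1)a$.

(b) Let $g_0g_1=0$, with algebras $F_0,F_1$. Two applications of
Lemma~\ref{lem:matricial}(c) give orthogonal projections $e_i\in F_i$ with
$g_i\tri e_i$. Then $(g_0+g_1)S\subseteq e_0F_0e_0+e_1F_1e_1$.

(c) For $a\in S$ we have $y(ga)=(ga)y=ayg$. Averaging over the unitary group
of $F_n$ gives a lift of $y$ with $y_n\in A\cap F_n'$. This commutant is
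isomorphic to a finite direct sum of corners of $A$, so $y_n$ may be chosen
with finite spectrum. Then $C^*(F_n,y_n)$ is finite-dimensional.

(d) By a diagonal argument, it suffices to obtain \eqref{eq:thin} for one $N$
and all $p$ in a finite set $P$, together with $\|\tilde gg-g\|\leq\delta$ for
a given $\delta\in(0,1)$. Choose $N|P|+1$ disjoint closed intervals
$I_i\subseteq(0,\delta)$. Let $\zeta_i,\eta_i:[0,1]\to[0,1]$ be continuous,
with $\zeta_i=0$ to the left of $I_i$, $\zeta_i=1$ to its right, and
$\eta_i=1$ on $I_i$. Take the $\eta_i$ with disjoint supports in $(0,1)$.
There are projections $e_{i,p}\in F$ with
$$
 (\zeta_i-\zeta_i^2)(g)p\tri e_{i,p}\tri\eta_i(g)p.
$$
For fixed $p$ they are orthogonal. In a given block and for a given $p$, the
inequality $N\rank e_{i,p}\leq\sum_{j\ne i}\rank e_{j,p}$ fails for at most
$N$ indices $i$. So each block has an index for which it holds for all
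$p\in P$. These choices define central projections $z_i\in F$ with sum $1$.
Take
$$
 \tilde g=\sum_iz_i\zeta_i(g),\qquad e=\sum_iz_ie_{i,p},\qquad
 e'=\sum_i\sum_{j\neq i}z_ie_{j,p}.
$$
The computation in (c) shows that $\tilde g$ commutes with $S$.
\end{proof}

The cutoffs in (a) need not commute. The next two lemmas replace them by a
single cutoff, first with control of traces and then with control of ideals.

\begin{lemma}\label{lem:trace}
There is $\delta>0$, depending only on $m$, with the following property. If
$S$ is small, $p\in\PP$ and $w\in S\cap A'$ is positive, then some $S$-cutoff
$g$ satisfies $\tau(gwp)\geq\delta\tau(wp)$ for all $\tau\in T(pQp)$.
\end{lemma}

\begin{proof}
Consider the universal unital $C^*$-algebra generated by self-adjoint partial
isometries $\bar u_0,\dots,\bar u_m$, and put $\bar y=\sum_l3^{-l-1}\bar u_l$.
If $\bar y$ vanishes in a representation, then so do all the $\bar u_l$,
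because a first nonzero term would have larger norm than the sum of the later
ones. By compactness, there is $c\in(0,1)$ such that $\rho(|\bar y|)\geq2c$
for every tracial state $\rho$ with $\sum_l\rho(\bar u_l^2)\geq1$.

We show that for any $S$-cutoffs $g_0,g_1$ there is an $S$-cutoff $g$ with
\begin{equation}\label{eq:merge}
 \tau(gwp)\geq c\,\tau((g_0+g_1)wp)\qquad(\tau\in T(pQp)).
\end{equation}
The lemma then follows from Lemma~\ref{lem:cutoff}(a), with $\delta=c^m$.

Let $S_1$ be a small algebra containing $S$ and the algebras of $g_0,g_1$. By
Lemma~\ref{lem:cutoff}(a) and (d), there are thin $S_1$-cutoffs
$k_0,\dots,k_m$, with algebras $F_l$, such that $\sum_lk_l\geq1$. The element
$b_l=k_l(g_0-g_1)wp$ is self-adjoint. It lies in $e_lF_le_l$, where
$e_l\in F_l$ is a projection with $k_lp\tri e_l\tri p$. Choose a central
self-adjoint unitary $z_l\in F_l$ such that a lift of $z_lb_l$ has nonnegative
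trace in every block. A self-adjoint matrix $b$ of trace zero has the form
$x^*x-xx^*$ with $\|x\|^2\leq2\|b\|$. Hence $\tau(z_lb_l)\geq0$ for all
$\tau\in T(pQp)$.

The elements $u_l=z_lk_l$ commute with $S_1$. Put $y=\sum_l3^{-l-1}u_l$. By
Lemma~\ref{lem:cutoff}(b) and (c), $g=y_+g_0+y_-g_1$ is an $S$-cutoff. We have
$$
 2g=|y|(g_0+g_1)+y(g_0-g_1),\qquad \tau(y(g_0-g_1)wp)\geq0.
$$
The formula $\rho(x)=\tau(x(g_0+g_1)wp)$ defines a positive trace on
$C^*(1,u_0,\dots,u_m)$. By thinness, the $u_l$ become partial isometries in
its GNS representation, and $\sum_l\rho(u_l^2)=\sum_l\rho(k_l)\geq\rho(1)$.
Therefore $\rho(|y|)\geq2c\rho(1)$, which gives \eqref{eq:merge}.
\end{proof}

For a projection $t\in Q$ represented by projections $t_n$, let
$\langle t\rangle$ be the ideal $\prod_\omega\overline{At_nA}$ of $Q$. It does
not depend on the representatives, and it may be larger than the ideal
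generated by $t$.

\begin{lemma}\label{lem:full}
If $S$ is small and $e\in S$ is a projection, then there are an $S$-cutoff $g$
and a projection $t\tri ge$ with $e\in\langle t\rangle$.
\end{lemma}

\begin{proof}
Choose $S$-cutoffs $h_l\tri g_l$ with algebras $F_l$ and $\sum_lh_l=1$, and
projections $t_l\in F_l$ with $h_le\tri t_l\tri g_le$. Then $\sum_lt_l\geq e$.

Work at coordinate $n$, suppressing this index. Start with the central support
$q_l$ of $t_l$ in $F_l$. For each pair $k<l$ in turn, form
$y=\sum_uuq_lq_kq_lu^*$, where $u$ runs over a finite group of unitaries
spanning $F_l$. This element commutes with $F_l$, dominates $q_lq_kq_l$, and
lies in the ideal generated by $q_k$. The hereditary subalgebra that it
generates in $A\cap F_l'$ contains a projection $r\leq q_l$ with
$\|(q_l-r)y(q_l-r)\|<n^{-2}$. Replace $q_l$ by $q_l-r$. Now
$\|q_kq_l\|<1/n$, earlier estimates of this kind persist, and the ideal
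generated by $q_0,\dots,q_m$ is unchanged. At the end, $q_lt_l$ generates the
same ideal as $q_l$, since $q_l$ commutes with $F_l$ and lies under the
central support of $t_l$.

In $Q$ the resulting projections $q_l$ are orthogonal. Take
$g=\sum_lq_lg_l$ and $t=\sum_lq_lt_l$, and apply Lemma~\ref{lem:cutoff}(b)
and (c).
\end{proof}

\begin{lemma}\label{lem:divide}
For every $M\geq1$ there is $N\geq1$ with the following property. Let
$F\subseteq A$ be finite-dimensional, and let $t\in F$ and $p\in A$ be
projections generating the same ideal. Suppose that $[p]=[t]+r$ in $V(A)$ and
$\tau(r)<1/(N+1)$ for all $\tau\in T(pAp)$. Then there are a
finite-dimensional algebra $F\subseteq\widetilde F\subseteq A$ and a
projection $s\in\widetilde F$ with
$$
 M[s]\leq[t]\ \text{ in }V(\widetilde F),\qquad
 r\leq2(m+1)[s]\ \text{ in }V(A).
$$
\end{lemma}

\begin{proof}
Put $K=m+1$, $M'=KM^2$ and $N=2KM+2KMM'$. We identify projections with their
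classes. Robert's theorem \cite{Rob} implies that $y\leq Kz$ in $V(A)$
whenever $(k+1)y\leq kz$ for some $k$.

We also use a consequence of refinement. If $nz\leq y_1+\dots+y_k$, then
\begin{equation}\label{eq:refine}
 z=\sum_\alpha z_\alpha\quad\text{with}\quad
 \sum_\alpha\alpha_jz_\alpha\leq y_j\quad(1\leq j\leq k),
\end{equation}
where $\alpha$ runs over $k$-tuples of nonnegative integers with sum $n$. To
see this, distribute each copy of $z$ among the $y_j$ and take a common
refinement of the $n$ decompositions. In particular, if $n=\sum_jn_j$, then
$z=\sum_jz_j$ with $n_jz_j\leq y_j$.

States on $V(pAp)$ come from traces \cite{BR,Haa}, and $t$ is an order unit.
Since $N\tau(r)<\tau(t)$ for every $\tau\in T(pAp)$, we have $(k+1)Nr\leq kt$
for some $k$ \cite[Proposition~2.1]{OPR}; this includes the case of no traces.
Thus $Nr\leq Kt$.

Write $t=\sum_jn_je_j$ in $V(F)$, with inequivalent minimal projections $e_j$,
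and put
$$
 s_0=\sum_j\lfloor n_j/M\rfloor e_j,\qquad e=\sum_{0<n_j<M}e_j.
$$
Then $Ms_0+e\leq t\leq2Ms_0+Me$. Hence $Nr\leq2KMs_0+KMe$, and so
$$
 r=r_0+r_1+\dots+r_{KM},\qquad 2KMr_0\leq2KMs_0,\qquad
 2M'r_i\leq e\quad(i\geq1).
$$
We construct $s_1\in V(A)$ with $M'r_i\leq M's_1\leq e$ for all $i\geq1$.
Start with $s_1=0$ and treat the indices in turn. If $e=M's_1+e'$, split
$r_i=r'+r''$ with $M'r'\leq M's_1$ and $M'r''\leq e'$, and replace $s_1$ by
$s_1+r''$.

Apply \eqref{eq:refine} to $M's_1\leq\sum_{0<n_j<M}e_j$. Under each of these
$e_j$ choose orthogonal projections, $\alpha_j$ of class $z_\alpha$ for each
$\alpha$. Connect the $M'$ projections belonging to the same $\alpha$ by
matrix units. Together with $F$ they generate a finite-dimensional algebra
$\widetilde F$, and $s_1$ lifts to a class satisfying $M's_1\leq e$ in
$V(\widetilde F)$. Put $s=s_0+KMs_1$. Then $Ms\leq Ms_0+e\leq t$ in
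$V(\widetilde F)$. Finally $2M'r\leq M'(2s)$ in $V(A)$, so $r\leq2Ks$.
\end{proof}

\begin{proposition}\label{prop:large}
There are an $A$-cutoff $g$ with algebra $F$, and projections $s_p,t_p\in F$
for $p\in\PP$, such that $t_p\tri gp$ and
$$
 M[s_p]\leq[t_p]\ \text{ in }V(F)\text{ for all }M,\qquad
 [p-t_p]\leq2(m+1)[s_p]\ \text{ in }V(Q).
$$
In particular, $(1-g)p$ lies in the ideal of $Q$ generated by $s_p$.
\end{proposition}

\begin{proof}
By a diagonal argument, it suffices to treat one $M$ and a finite set
$P\subseteq\PP$. Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $0$ on
$[0,\frac12]$ and to $1$ on $[\frac23,1]$.

An $A$-cutoff $g$ can be enlarged as follows. Choose a thin $A$-cutoff $g_1$
with $g\tri g_1$, a small algebra $S$ containing $g_1$, and an $S$-cutoff
$g_2$. By Lemma~\ref{lem:cutoff}(b),
$$
 \tilde g=\chi(g_1)+\chi(1-g_1)g_2
$$
is an $A$-cutoff, and $g\tri\tilde g$. Given $p\in P$, we use two choices of
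$g_2$.

First, take $g_2$ from Lemma~\ref{lem:trace} with $w=1-g_1$. By thinness,
$$
 \tau((1-\tilde g)p)=\tau((1-g_2)(1-g_1)p)\leq(1-\delta)\tau((1-g)p)
 \qquad(\tau\in T(pQp)).
$$

Second, choose projections $e_\pm$ with
$$
 (g_1-\tfrac23)_+p\tri e_+\tri\chi(g_1)p,\qquad
 (\tfrac13-g_1)_+p\tri e_-\tri\chi(1-g_1)p.
$$
Lemma~\ref{lem:matricial}(c) applies because, by real rank zero, every
positive element of $Q$ lies in a matricial algebra. Include $e_-$ in $S$, and
take $g_2$ and $t_-\tri g_2e_-$ from Lemma~\ref{lem:full}. The projection
$t=e_++t_-$ satisfies $t\tri\tilde gp$, and $p\in\langle t\rangle$ by
\eqref{eq:thinideal}.

Both gains persist under further enlargement. Let $N$ be as in
Lemma~\ref{lem:divide}. Starting from $g=0$, finitely many steps produce a
cutoff $g$ such that, for every $p\in P$, we have $\tau((1-g)p)\leq1/(N+2)$ on
$T(pQp)$ and $p\in\langle t\rangle$ for some projection $t\tri gp$.

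Choose a cutoff $\tilde g$ with $g\tri\tilde g$ and the same algebra $F$, and
projections $t_p\in F$ with $gp\tri t_p\tri\tilde gp$. Then
$p\in\langle t_p\rangle$ and $\tau(p-t_p)\leq1/(N+2)$ on $T(pQp)$. So
Lemma~\ref{lem:divide} applies at $\omega$-most coordinates. Apply it
successively for the members of $P$, enlarging $F_n$ each time. The cutoff
$\tilde g$ with the enlarged algebra has the required properties.
\end{proof}

Fix the data of Proposition~\ref{prop:large}. The right ideal
$$
 \mathcal J=\{v\in F:gv=v\}
$$
is a Hilbert $F$-module. It is invariant under left multiplication by $A$,
since $av=(ga)v$, and it is orthogonal to $(1-g)F$. In the next lemma it is
essential that $P$ does not depend on the subspaces $K_i$.

\begin{lemma}\label{lem:embed}
For every finite $G\subseteq A$ and $\eps>0$ there is a finite set $P$ of
projections of $A$ with the following property. For $1\leq i\leq n$, let
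$\pi_i$ be a unital representation of $A$ on a Hilbert space, and let $K_i$ be
a finite-dimensional subspace with projection $r_i$. Let $q_i\in\PP$ lie in
the ideal generated by $p$ whenever $p\in P$ and $\pi_i(p)\ne0$. Then there is
an isometric $F$-module map $W:\bigoplus_iK_i\otimes s_{q_i}F\to\mathcal J$
with
$$
 \Big\|W^*aW-\bigoplus_ir_i\pi_i(a)r_i\otimes1\Big\|<\eps\qquad(a\in G).
$$
\end{lemma}

\begin{proof}
We may assume that $1\in G=G^*$. Let $\delta>0$. Choose $A$-cutoffs
$h_l\tri g_l$ with $\sum_lh_l=1$, and projections $e_l$ in their algebras with
$h_l\tri e_l\tri g_l$. Then $e_lAe_l$ lies in the algebra of $g_l$. Passing to
a coordinate, we obtain finite-dimensional algebras $F_l\subseteq A$ with
units $e_l$, positive elements $h_l\in F_l$ with $\sum_lh_l\leq2$, and
elements $a_l\in F_l$ for $a\in G$, such that
$$
 \|e_lae_l-a_l\|<\delta,\qquad
 \Big\|a-\sum_lh_l^{1/2}a_lh_l^{1/2}\Big\|<\delta.
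$$
Index the simple summands of all the $F_l$ by $j$. If the summand
$M_{k_j}\subseteq F_l$ has matrix units $e_{st}$, put
$$
 p_j=e_{11},\qquad c_j=(e_{11},e_{21},\dots,e_{k_j1}),\qquad
 b_j=c_j^*h_l^{1/2},
$$
and let $\alpha_j(a)\in M_{k_j}$ be the component of $a_l$. Then
$\sum_jb_j^*b_j\leq2$ and
$$
 \|c_j^*ac_j-\alpha_j(a)\otimes p_j\|<\delta,\qquad
 \Big\|a-\sum_jb_j^*\alpha_j(a)b_j\Big\|<\delta.
$$
Let $P$ consist of the $p_j$.

Given $\pi_i,K_i,q_i$, expand the entries of $\pi_i(b_j)|_{K_i}$ in a finite
orthonormal family in the range of $\pi_i(p_j)$. This gives finitely many
operators $V_\beta:K_i\to\C^{k_j}$, indexed by triples $\beta=(i,j,t)$ with
$\pi_i(p_j)\neq0$, such that for each $i$
$$
 \sum_{j,t}V_\beta^*V_\beta\leq2,\qquad
 \Big\|\sum_{j,t}V_\beta^*\alpha_j(a)V_\beta-r_i\pi_i(a)r_i\Big\|<\delta.
$$

For each $\beta$ there is a projection $t_\beta\in F$ with $t_\beta\tri gp_j$
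and $M[s_{q_i}]\leq[t_\beta]$ in $V(F)$ for all $M$. Indeed, write
$q_i=\sum_{\mu=1}^kz_\mu^*z_\mu$ with $z_\mu\in p_jA$, and put
$y_\mu=z_\mu t_{q_i}\in\mathcal J$. Then $\sum_\mu y_\mu^*y_\mu=t_{q_i}$. Hence
$[t_{q_i}]\leq k[t_\beta]$ for a projection $t_\beta$ in the hereditary
subalgebra of $F$ generated by $\sum_\mu y_\mu y_\mu^*$. The assertion follows
because $V(F)$ is unperforated.

We next choose $v_\beta\in F$ with $v_\beta^*v_\beta=s_{q_i}$,
$v_\beta v_\beta^*\leq t_\beta$, and
\begin{equation}\label{eq:orth}
 v_\beta^*c_j^*ac_{j'}v_{\beta'}=0\qquad(a\in G,\ \beta\neq\beta').
\end{equation}
After splitting $F$ by finitely many central projections, we may assume that
the classes $[s_{q_i}]$ are totally ordered. Choose the $v_\beta$ in increasing
order of these classes. At each step, \eqref{eq:orth} asks that $v_\beta^*y=0$
for finitely many $y\in F$, each having a lift whose rank in every block is at
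most that of $s_{q_i}$. As $t_\beta$ contains arbitrarily many copies of
$s_{q_i}$, a dimension count in each block gives $v_\beta$.

For $\xi\in K_i$ and $z\in s_{q_i}F$, put
$W_0(\xi\otimes z)=\sum_{j,t}c_j(V_\beta\xi)v_\beta z\in\mathcal J$. By
\eqref{eq:orth} and the estimates above, $W_0^*aW_0$ is within $3\delta$ of
$\bigoplus_ir_i\pi_i(a)r_i\otimes1$ for $a\in G$. In particular
$\|W_0^*W_0-1\|\leq3\delta$. So $W=W_0(W_0^*W_0)^{-1/2}$ works if $\delta$ is
small enough in terms of $G$ and $\eps$.
\end{proof}

\section{Cycles with prescribed K-theory}

We now decompose a representation after adding an absorbing one. In this
section $A$ is separable, unital, nuclear and of real rank zero, and it
satisfies conditions (ii) and (iii) of Theorem~\ref{thm:main}. All its
subquotients then satisfy the UCT. We fix $L$ and $X$ as in Section~2.

A \emph{module} is a functor from the poset $X$ to abelian groups. A filtered
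algebra $Y$ has a module $K_0(Y_\bullet)$. Direct sums of the modules of the
$\C_x$ are called \emph{free}. They are projective.

\begin{lemma}\label{lem:resolution}
There is an exact triangle $SA\to R\to P\to A$ in $KK_X$ with the following
properties.
\begin{enumerate}
\item[(a)] $P$ is a countable direct sum of algebras $\C_x$.
\item[(b)] $M=K_0(R_\bullet)$ is the union of an increasing sequence of free
submodules $M^n$.
\item[(c)] The map $KK_X(R,Y)\to\Hom(M,K_0(Y_\bullet))$ is surjective for
every filtered $Y$. It is injective if $K_1(Y_x)=0$ for all $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ have one summand $\C_x$ for each $x\in X$ and each class in $V(A_x)$.
Send the summands to orthogonal projections in $\K\otimes A$ representing
these classes, and let $R$ be the mapping cone. It is a nuclear algebra over
$X$ whose fibers satisfy the UCT.

Let $Z\subseteq X$ be locally closed. By lifting of projections and refinement,
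$K_0(P(Z))\to K_0(A(Z))$ is onto. Therefore $K_1(R(Z))=0$, and
$$
 0\to K_1(A(Z))\to K_0(R(Z))\to K_0(P(Z))
$$
is exact. By (iii), $K_0(R(Z))$ is torsion-free. The six-term and
Mayer--Vietoris sequences now show that the groups $M(U)=K_0(R(U))$, for $U$
open, are subgroups of $K_0(R)$ satisfying
$$
 M(U\cup V)=M(U)+M(V),\qquad M(U\cap V)=M(U)\cap M(V).
$$
They also show that $M_x/M_{<x}$ is torsion-free, where
$M_{<x}=\sum_{y<x}M_y$.

Suppose that a finite list of elements is given in each $M_x$. Go through $X$
from the top down. At $x$, the list generates a free subgroup of $M_x/M_{<x}$;
lift a basis to a set $\mathcal B_x\subseteq M_x$. Each listed element is a
combination of $\mathcal B_x$ plus a sum of elements of the groups $M_y$,
$y<x$. Add these elements to the lists at the corresponding $y$. At the end,
the list at $x$ lies in the span of $\bigcup_{y\leq x}\mathcal B_y$.

The union of the $\mathcal B_x$ is linearly independent. Indeed, if $x$ is
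maximal among the indices occurring in a relation, the intersection formula
puts the part involving $\mathcal B_x$ in $M_{<x}$, so its coefficients vanish.
Thus the lists lie in a finitely generated free submodule. As $M$ is
countable, (b) follows.

The telescope $0\to\bigoplus_nM^n\to\bigoplus_nM^n\to M\to0$ is a free
resolution. By (K2), it is induced by morphisms $P_2\to P_1\to R$ with zero
composite, where $P_1$ and $P_2$ are direct sums of algebras $\C_x$. The
resulting morphism from the cone of $P_2\to P_1$ to $R$ induces isomorphisms
on $K_*$ at every $x$. It is invertible by (K2) and (K3). The long exact
sequence for $KK_X(-,Y)$ gives (c).
\end{proof}

For subalgebras $C,D\subseteq B$, put
\begin{align*}
 T(D,B,C)&=\{b\in C([0,1],B):b(0)\in D,\ b(1)\in C\},\\
 Z(D,B)&=T(D,B,0).
\end{align*}
Filtrations on such algebras are defined pointwise.

\begin{definition}\label{def:square}
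An \emph{admissible square} consists of filtered algebras of real rank zero
with filtered inclusions $E\subseteq C\subseteq B$ and
$E\subseteq D\subseteq B$, together with a filtered homomorphism
$\theta:A\to M(E)$. We put $T=T(D,B,C)$, regard $E$ as the constant paths in
$T$, and require the following for all $x\in X^+$.
\begin{enumerate}
\item[(S1)] $E$ is a direct sum of copies of $\K$ and contains an approximate
unit for $B$.
\item[(S2)] $K_1(C_x)=K_1(D_x)=0$.
\item[(S3)] For $Y=B,C,D,T$, every projection in $Y_x$ is equivalent in $Y_x$
to a projection in $E_x$.
\item[(S4)] If $p\in A^+\setminus A^x$ is a projection, then every projection
in $E_x$ is equivalent in $E$ to a subprojection of $\theta^+(p)$.
\end{enumerate}
\end{definition}

By (S1), all these algebras are stable and $\theta$ acts on them by
multipliers. By (S3), $E_x$ is full in every fiber of $T_x$, and hence in
$T_x$. So $T_x$ has an approximate unit of projections, and
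$K_0(E_x)\to K_0(T_x)$ is onto.

\begin{lemma}\label{lem:lift}
Given an admissible square and $\kappa\in KK_X^1(A,Z(D,B))$, there is a square
of separable algebras $Y\subseteq Y'\subseteq Y_\omega$, for $Y=E,C,D,B$,
filtered by $Y_x'=Y'\cap(Y_x)_\omega$, with the following properties.
\begin{enumerate}
\item[(a)] $E'$ has real rank zero and contains an approximate unit for $B'$.
\item[(b)] $\theta$ acts on each $Y'$ as a full homomorphism.
\item[(c)] The image $\kappa'$ of $\kappa$ in $KK_X^1(A,Z(D',B'))$ comes from
$KK_X^1(A,Z(E',C'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work in the ultrapowers. By Lin's theorem \cite{Lin}, in a unital
algebra of real rank zero every unitary homotopic to $1$ is a limit of
unitaries with finite spectrum. It is therefore joined to $1$ by a
$4$-Lipschitz path. Hence (S2) passes to the ultrapowers. So do (S4), and (S3)
for $B,C,D$. Every element of $(Y_x)_\omega$ is supported under a projection
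of $(Y_x)_\omega$, and every element of $B_\omega$ is supported under a
projection of $E_\omega$. Thus (a) and (b) hold for the ultrapowers.

Put $T_x^\omega=T((D_x)_\omega,(B_x)_\omega,(C_x)_\omega)$. The exact sequence
$$
 K_0(D_x\oplus C_x)\to K_0(B_x)\to K_1(T_x)\to K_1(D_x\oplus C_x)
$$
together with (S2) and (S3) gives $K_1(T_x)=0$. In the same way,
$K_1(T_x^\omega)=0$.

A sequence $(z_n)$ in $K_0(E_x)$ defines a class in $K_0((E_x)_\omega)$, and
this assignment is additive. If every $z_n$ vanishes in $K_0(T_x)$, then the
class vanishes in $K_0(T_x^\omega)$. Indeed, by (S3) we can write
$z_n=[y_n^*y_n]-[y_ny_n^*]$, where $y_n\in T_x$ is a partial isometry whose
initial and final projections lie in $E_x$. The unitary path $y_n(0)^*y_n(t)$
lies in a corner of $B$, so it can be replaced by a $4$-Lipschitz path with
the same endpoints. Then $(y_n)$ defines an element of $T_x^\omega$.

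Let $j:Z(D,B)\to T$ be the inclusion, and use the notation of
Lemma~\ref{lem:resolution}. Since $KK_X^1(P,T)=0$, we have
$j_*\kappa=\eta\circ\partial$ for some $\eta\in KK_X(R,T)$, where
$\partial\in KK^1_X(A,R)$ comes from the triangle. As $M^n$ is free,
$\eta_*|_{M^n}$ lifts to a module map $\lambda_n:M^n\to K_0(E_\bullet)$. The
sequences $(\lambda_n(z))_n$ define a module map
$$
 \lambda:M\to K_0((E_\bullet)_\omega).
$$
For $z\in M^k_x$, apply the previous paragraph to
$\lambda_n(z)-\lambda_k(z)$, $n\geq k$. It shows that $\lambda(z)$ and
$\eta_*(z)$ have the same image in $K_0(T_x^\omega)$.

Since $M$ is countable and $K$-theory is continuous, the usual closing-off
argument \cite[II.8.5]{Bl2} gives separable algebras $Y'$ satisfying (a) and
(b) for which, with $T'=T(D',B',C')$, we have $K_1(T'_x)=0$ and $\lambda$ lifts
to a module map into $K_0(E'_\bullet)$ agreeing with $\eta_*$ in
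$K_0(T'_\bullet)$. By Lemma~\ref{lem:resolution}(c), the image of $\eta$ in
$KK_X(R,T')$ comes from $KK_X(R,E')$. Hence $j_*\kappa'$ comes from
$KK_X^1(A,E')$.

Consider the following diagram. Its rows have the filtered section
$c\mapsto(t\mapsto tc)$.
$$
\begin{array}{ccccccccc}
0&\to&Z(E',C')&\to&T(E',C',C')&\to&C'&\to&0\\
&&\downarrow&&\downarrow&&\|&&\\
0&\to&Z(D',B')&\to&T'&\to&C'&\to&0
\end{array}
$$
The map $E'\to T'$ factors through $T(E',C',C')$, so $j_*\kappa'$ lifts to a
class over that algebra. This class vanishes over $C'$, and so comes from some
$\kappa_0\in KK_X^1(A,Z(E',C'))$. The difference between $\kappa'$ and the
image of $\kappa_0$ is killed by $j_*$. It is therefore the boundary of a
class in $KK_X(A,C')$. By naturality, this boundary also comes from
$Z(E',C')$.
\end{proof}

\begin{proposition}\label{prop:stable}
Fix an admissible square, and let $\Theta$ be the infinite repeat of $\theta$.
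Let $f:A\to\LL(H)$ be a cycle over $D$, and let $\phi:A\to\LL(H\otimes_DB)$ be
a filtered homomorphism such that every $\phi(a)-f(a)\otimes1$ is compact. Put
$$
 \hat H=H\oplus\ell^2(D),\qquad\hat f=f\oplus\Theta,\qquad
 \hat\phi=\phi\oplus\Theta.
$$
For every finite $G\subseteq A$ and $\eps>0$ there are a finite-dimensional
algebra $E_1\subseteq\K(\hat H)$, a positive contraction $h_1\in E_1$, and a
compact partial isometry $v:\ell^2(B)\to\hat H\otimes_DB$, such that
$$
 v^*v\in\K\otimes E,\qquad vv^*=1_{E_1},\qquad E_1\subseteq v(\K\otimes C)v^*,
$$
and, for $a\in G$,
\begin{equation}\label{eq:stable}
\begin{gathered}
 \|[h_1,\hat\phi(a)]\|<\eps,\qquad
 \|(1-h_1)(\hat\phi(a)-\hat f(a))\|<\eps,\\
 h_1\hat\phi(a)\in_\eps v(\K\otimes C)v^*,\qquad
 h_1(1-h_1)\hat\phi(a)\in_\eps E_1.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
The path $(1-t)f+t\phi$ is a cycle on $H\otimes_DZ(D,B)$. Apply
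Lemma~\ref{lem:lift} to its class. Until the last paragraph we work over the
new square, so that $\hat f$ acts on
$\hat H'=(H\otimes_DD')\oplus\ell^2(D')$. Fullness can be checked in the
fibers, so Lemma~\ref{lem:absorb} also applies to the path algebras below.

By (K4) and Lemma~\ref{lem:absorb}, there are a cycle $\tau$ on
$\ell^2(Z(E',C'))$, having $\Theta$ as a direct summand, and a unitary $W$ of
Hilbert $Z(D',B')$-modules, such that
$$
 W\tau(a)W^*-\big((1-t)\hat f(a)+t\hat\phi(a)\big)
$$
is compact for all $a$. Over the contractible algebra $C_0([0,1),C')$ the
class of $\tau$ is zero, so there $\tau\sim\Theta$. Hence $\tau$ agrees modulo
compact operators with a filtered homomorphism $\psi$ over that algebra.

Evaluate at $t\in[0,1)$ and put $\Psi_t=W_t\psi_tW_t^*$. Put
$\Psi_1=\hat\phi$. Then $t\mapsto\Psi_t(a)-\hat\phi(a)$ is a norm continuous
path of compact operators on $[0,1]$. At $t=0$ we have
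\begin{equation}\label{eq:zero}
\begin{gathered}
 W_0\in\LL(\ell^2(D'),\hat H'),\qquad\tau_0(a)\in M(\K\otimes E'),\\
 \psi_0(a)-\tau_0(a)\in\K\otimes C'.
\end{gathered}
\end{equation}

Let $\delta=\eps/10$. Choose $0=t_0<\dots<t_n=1$ such that consecutive maps
$\Psi_{t_i}$ differ by less than $\delta$ on $G$, and put
$\Xi=\bigoplus_{0<i<n}\Psi_{t_i}$. A cyclic permutation matrix $\exp(ib)$, with
$b\in M_n$ self-adjoint, conjugates $\Psi_0\oplus\Xi$ to within $\delta$ of
$\hat\phi\oplus\Xi$ on $G$. Both maps are compact perturbations of
$1_n\otimes\hat\phi$. So the same estimate holds for the unitary
$\exp(ib\otimes e)$, if $e$ is far enough out in an approximate unit of compact
operators that is quasicentral for $\hat\phi(A)$. This unitary is a compact
perturbation of $1$.

By Lemma~\ref{lem:absorb}, $\Xi\oplus\Theta$ is unitarily equivalent to
$\Theta$ up to $\delta$ on $G$. Add $\Theta$ to each of
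$\tau_0,\psi_0,\hat f,\hat\phi$, add $1$ to $W_0$, and identify
$\Theta\oplus\Theta$ with $\Theta$ by reindexing. This preserves
\eqref{eq:zero}, and now there is a unitary $u\in1+\K\otimes B'$ with
\begin{equation}\label{eq:conj}
 \|W_0u\psi_0(a)u^*W_0^*-\hat\phi(a)\|<4\delta\qquad(a\in G).
\end{equation}
After a small perturbation, $u\in1+q(\K\otimes B')q$ for a projection
$q\in\K\otimes E'$.

Choose an increasing approximate unit of projections of $\K\otimes E'$ starting
with $q$. Its convex hull contains an approximate unit that is quasicentral
for $\tau_0(A)$. Let $h$ be a late member of it, so that $q\leq h\leq q'$ for
a projection $q'\in\K\otimes E'$. Then $u$ commutes with $h$ and $q'$. Put
$$
 w=W_0q',\qquad v=wu,\qquad h_1=whw^*=vhv^*,\qquad k=(h-h^2)^{1/2}.
$$
If $h$ is late enough, then \eqref{eq:zero} and \eqref{eq:conj} give the first
line of \eqref{eq:stable}, as well as
$$
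 \|h_1\hat\phi(a)-vh^{1/2}\psi_0(a)h^{1/2}v^*\|<\eps,\qquad
 \|h_1(1-h_1)\hat\phi(a)-wk\tau_0(a)kw^*\|<\eps.
$$
Here $h^{1/2}\psi_0(a)h^{1/2}\in\K\otimes C'$ and
$k\tau_0(a)k\in(q'-q)(\K\otimes E')(q'-q)$.

It remains to return to the original square. Since $Y'\subseteq Y_\omega$,
compact operators between our modules over $Y'$ are represented by bounded
sequences of compact operators between the corresponding modules over $Y$.
This respects norms, products, and multiplication by $\hat f(a)$ and
$\hat\phi(a)$. The relations $q\leq h\leq q'$ and $w^*w=q'$ lift, and so does
the unitary $u$ supported under $q$. Lift also the two approximants above for
each $a\in G$, and choose a coordinate at which all the estimates hold. There,
put
$$
 E_1=w\big(\C q+(q'-q)(\K\otimes E)(q'-q)\big)w^*.
$$
This algebra is finite-dimensional by (S1) and contains $h_1$. As $u$ commutes
with the algebra in parentheses, $E_1\subseteq v(\K\otimes C)v^*$.
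\end{proof}

\section{The three-zone construction}

Our decompositions will have three zones, and they will lie in a matrix
algebra over $A$. The following lemma removes both defects. Its use of
spectral projections in the overlaps resembles the three-corner argument
of \cite{AL}.

\begin{definition}
Let $G$ be a finite subset of a $C^*$-algebra $R$. A \emph{$(G,\eps)$-chain}
consists of finite-dimensional subalgebras $C_0,C_1,C_2,E_1,E_2$ of $R$ and
positive contractions $h_j\in E_j$, such that $\|h_2h_1-h_1\|<\eps$ and, for
$j=1,2$ and $a\in G$,
\begin{gather*}
 E_j\subseteq_\eps C_{j-1},\qquad E_j\subseteq_\eps C_j,\qquad
 \|[h_j,a]\|<\eps,\qquad h_j(1-h_j)a\in_\eps E_j,\\
 h_1a\in_\eps C_0,\qquad(h_2-h_1)a\in_\eps C_1,\qquad(1-h_2)a\in_\eps C_2.
\end{gather*}
\end{definition}

\begin{lemma}\label{lem:chain}
Let $p\in R$ be a projection such that $A=pRp$ is separable. If $R$ contains a
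$(G,\eps)$-chain for every finite $G\subseteq A$ and every $\eps>0$, then $A$
has complexity rank at most one.
\end{lemma}

\begin{proof}
An ultraproduct of chains gives matricial algebras $C_j,E_j\subseteq R_\omega$
and elements $h_1\tri h_2$ for which all the conditions hold exactly, for all
$a\in A$. The element $x=(2-h_1-h_2)p$ lies in $A_\omega\cap A'$ and has
spectrum in $[0,2]$. Using functional calculus in $A_\omega$, we have
$h_1p=(1-x)_+$ and $h_2p=\min(1,2-x)$. Since
$h_j\in E_j\subseteq C_{j-1}\cap C_j$, polynomial approximation gives, for
$\varphi\in C[0,2]$,
\begin{equation}\label{eq:zones}
\begin{aligned}
 \varphi(x)A&\subseteq C_j&&\text{if $\varphi$ vanishes outside $(j-1,j+1)$},\\
 \varphi(x)A&\subseteq E_j&&\text{if $\varphi$ vanishes outside $(j-1,j)$}.
\end{aligned}
\end{equation}

Lift the unitary $\exp(2\pi ih_jp)\in1+E_j$ to unitaries in $1+E_{j,n}$, and
take their spectral projections for the closed left half-plane. They define a
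projection $e_j\in E_j$ with $e_j\leq p$. It commutes with $x$, the spectrum
of $x$ in its corner lies in $[j-\frac34,j-\frac14]$, and it is a unit for
every function of $x$ supported in that interval. In particular $e_1e_2=0$.

In the corner of $p-e_1-e_2$, the spectrum of $x$ lies within $\frac14$ of
$\{0,1,2\}$. Let $p_0,p_1,p_2$ be the corresponding spectral projections. Then
$p_j=\varphi_j(x)(p-e_1-e_2)$ for a function $\varphi_j$ supported within
$\frac12$ of $j$, so $p_j\in C_j$. Define
\begin{align*}
 E&=\C p_0+e_1E_1e_1+\C p_1+e_2E_2e_2+\C p_2,\\
 C&=\C p_0+(e_1+p_1+e_2)C_1(e_1+p_1+e_2)+\C p_2,\\
 D&=(p_0+e_1)C_0(p_0+e_1)+\C p_1+(e_2+p_2)C_2(e_2+p_2).
\end{align*}
These are matricial algebras with unit $p$, and $E\subseteq C\cap D$.

Let $h=\varphi(x)$, where $0\leq\varphi\leq1$, $\varphi=1$ on
$[\frac23,\frac43]$, and $\varphi=0$ outside $(\frac13,\frac53)$. Then
$h=he_1+p_1+he_2\in E$. The element $p-h$ is a sum of two functions of $x$,
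supported under $p_0+e_1$ and $e_2+p_2$. The element $h(p-h)$ is a sum of two
functions of $x$, supported under $e_1$ and $e_2$. So \eqref{eq:zones} gives
$$
 hA\subseteq C,\qquad(p-h)A\subseteq D,\qquad h(p-h)A\subseteq E.
$$
By Lemma~\ref{lem:matricial}(a) and (b), suitable coordinates satisfy
Definition~\ref{def:rank}.
\end{proof}

\section{Main results}

We build an admissible square around the remainder of
Proposition~\ref{prop:large}. We then transport the decomposition of
Proposition~\ref{prop:stable} into a matrix algebra over $A_\omega$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $A$ has complexity rank at most one. Condition (i) holds by
Theorem~\ref{thm:known}. A decomposition as in Definition~\ref{def:rank} gives
a chain with $h_1=h$, $h_2=1$ and $E_2=C_2=\C1$. So by Lemma~\ref{lem:chain},
every corner of every quotient of $A$ has complexity rank at most one. By real
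rank zero, each $J/I$ is an inductive limit of corners of $A/I$. These corners
are nuclear, satisfy the UCT, and have torsion-free $K_1$. Hence (ii) and
(iii) hold.

Conversely, assume (i)--(iii). Let $G$ be a finite self-adjoint set of
contractions in $A$, and let $\eps>0$. By Lemma~\ref{lem:chain}, it suffices
to find a $(G,5\eps)$-chain in $\K\otimes A$, where $A$ is the upper left
corner.

Take $g,F,s_p$ from Proposition~\ref{prop:large}. Take $P$ from
Lemma~\ref{lem:embed}, for the set $G\cup\{a^*a:a\in G\}$ and the tolerance
$\eps^2/3$. Let $L$ be the lattice generated by $0$, $A$ and the ideals
generated by the members of $P$. It is distributive and finitely generated,
hence finite. For $x\in X^+$, let $\pi_x$ be a unital representation of $A^+$
on a separable Hilbert space $H_x$, with kernel $A^x$ and infinite
multiplicity. By \eqref{eq:prime},
\begin{equation}\label{eq:P}
 x\in X,\ p\in P,\ \pi_x(p)\neq0\quad\Longrightarrow\quad
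 A_x\subseteq\overline{ApA}.
\end{equation}

\emph{Step 1: coefficient algebras.}
The algebra $F$ has real rank zero, stable rank one and trivial $K_1$. By
\cite[II.8.5]{Bl2}, it has a separable unital subalgebra $D_0$ with the same
properties that contains $gA$ and all the $s_p$. By stable rank one, every
ideal of $D_0$ has trivial $K_1$. Choose a separable algebra $B_0\subseteq Q$
of real rank zero, containing $A$ and $D_0$, in which each $(1-g)p$,
$p\in\PP$, lies in the ideal generated by $s_p$. Put
$$
 \Sigma_x=\{s_q:q\in\PP\cap A_x\}\quad(x\in X),\qquad\Sigma_\infty=\{1\}.
$$
Let $B_{0,x}$ be the ideal of $B_0$ generated by $\Sigma_x$, and put
$D_{0,x}=D_0\cap B_{0,x}$. Then
\begin{equation}\label{eq:filtered}
 (1-g)A_x\subseteq B_{0,x}\qquad(x\in X).
\end{equation}

Let $\Gamma$ be the countable set of pairs $(x,q)$, where $x\in X^+$ and $q$
runs over projections representing the nonzero classes of $V(B_{0,x})$. Put
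$$
 D_1=D_0\oplus c_0(\Gamma),\qquad
 D_{1,x}=D_{0,x}\oplus c_0(\{(y,q)\in\Gamma:y\leq x\}).
$$
A Hilbert $D_1$-module $N$ consists of a Hilbert $D_0$-module $N_0$ and
Hilbert spaces $N_{(x,q)}$. It induces the Hilbert $B_0$-module
$$
 \Ind N=(N_0\otimes_{D_0}B_0)\oplus
 \bigoplus_{(x,q)\in\Gamma}N_{(x,q)}\otimes q\ell^2(B_0),
$$
and $\K(N)\subseteq\K(\Ind N)$. Call the range of a projection in
$\K\otimes D_{1,x}$ an \emph{$x$-module}. By the choice of $\Gamma$, the range
of every projection in $\K\otimes B_{0,x}$ is isomorphic to $\Ind d$ for some
$x$-module $d$.

\emph{Step 2: the square.}
An \emph{$x$-triple} $(d,c,w)$ consists of nonzero $x$-modules $d,c$ and a
unitary $w:\Ind d\to\Ind c$. By separability, there are only countably many up
to isomorphism of $d,c$ and homotopy of $w$. Choose a countable family of
$x_\nu$-triples $(d_\nu,c_\nu,w_\nu)$ in which, for each $x\in X^+$, every
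class of $x$-triples occurs infinitely often with $x_\nu=x$. Put
$$
 N_D=\bigoplus_\nu H_{x_\nu}\otimes d_\nu,\qquad
 N_C=\bigoplus_\nu H_{x_\nu}\otimes c_\nu,
$$
and identify $\Ind N_C$ with $\Ind N_D$ through the $w_\nu$. Define
\begin{gather*}
 B=\K(\Ind N_D),\qquad C=\K(N_C),\qquad D=\K(N_D),\\
 E=\bigoplus_\nu\K(H_{x_\nu})\otimes1,\qquad
 \theta=\bigoplus_\nu\pi_{x_\nu}|_A\otimes1.
\end{gather*}
The algebras $B,C,D$ are Morita equivalent to $B_0,D_1,D_1$, respectively,
and inherit their filtrations. Let $E_x$ consist of the summands with
$x_\nu\leq x$. If $\pi_y(A_x)\ne0$, then $y\leq x$; so $\theta$ is filtered.

The square is admissible. Conditions (S1) and (S2) are immediate, and (S4)
holds because $A^y\subseteq A^x$ for $y\leq x$. The triples $(d,d,1)$ give
(S3) for $B,C,D$. For $T$, let $e\in T_x$ be a nonzero projection. There is a
continuous path of partial isometries $y(t)\in B_x$ from $e(0)$ to $e(t)$,
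with $y(0)=e(0)$. The $x$-triple $(e(0)N_D,e(1)N_C,y(1))$ is in the class of
some $(d_\nu,c_\nu,w_\nu)$ with $x_\nu=x$. Let $e_\nu$ be a minimal projection
in the corresponding summand of $E$. We obtain partial isometries
$\alpha\in D$ from $e_\nu$ to $e(0)$ and $\beta\in C$ from $e_\nu$ to $e(1)$,
and a unitary path $z(t)$ in $e_\nu Be_\nu$ from $e_\nu$ to
$\alpha^*y(1)^*\beta$. The path $y(t)\alpha z(t)$ lies in $T_x$ and implements
an equivalence between $e_\nu$ and $e$.

\emph{Step 3: the first cut.}
Let $H_0=\overline{(1-g)D_0}$, so that $\Ind H_0=\overline{(1-g)B_0}$. Let
$f(a)$ be multiplication by $ga$ on $H_0$, and let $\phi(a)$ be multiplication
by $a$ on $\Ind H_0$. Their difference $(1-g)a$ is compact. By
\eqref{eq:filtered}, $f$ is a cycle and $\phi$ is filtered. Apply
Proposition~\ref{prop:stable} through the Morita equivalences of Step~2. Put
$$
 N=H_0\oplus(\ell^2\otimes N_D),\qquad\MM=\Ind N.
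$$
We obtain $h_1\in E_1\subseteq\K(N)$ and a compact partial isometry
$v:\ell^2\otimes\Ind N_C\to\MM$ satisfying \eqref{eq:stable}.

\emph{Step 4: the second cut.}
Each $\Ind d_\nu$ is a direct summand, with nonzero complement, of a finite
direct sum of modules $sB_0$ with $s\in\Sigma_{x_\nu}$. The complement is
isomorphic to $\Ind d_{\nu'}$ for infinitely many $\nu'$ with
$x_{\nu'}=x_\nu$. So we can partition the index set into pairs
$\mu=\{\nu,\nu'\}$, with common label $x_\mu$, and fix isomorphisms
$$
 \Ind(d_\nu\oplus d_{\nu'})\cong\bigoplus_is_{\mu,i}B_0,\qquad
 s_{\mu,i}\in\Sigma_{x_\mu},
$$
where each sum is finite. Put $H_\mu=\ell^2\otimes H_{x_\mu}$ and
$\pi_\mu=1\otimes\pi_{x_\mu}$. Then
\begin{equation}\label{eq:M}
 \MM=\Ind H_0\oplus\bigoplus_{\mu,i}H_\mu\otimes s_{\mu,i}B_0,\qquad
 \Theta=\bigoplus_\mu\pi_\mu\otimes1.
\end{equation}
The subalgebra
$$
 \EE=\K(H_0)\oplus\bigoplus_\mu\K(H_\mu)\otimes1\subseteq\K(N)
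$$
has $\hat f(A)$ among its multipliers. It contains an increasing approximate
unit of projections for $\K(\MM)$.

Move $E_1$, $h_1$ and $v$ by a unitary in $1+\K(N)$ close to $1$, so that
$1_{E_1}\leq r_0$ for a projection $r_0\in\EE$ and \eqref{eq:stable} still
holds. Using a quasicentral approximate unit, choose $h_2\in\EE$ and a
projection $r\in\EE$ with $r_0\leq h_2\leq r$ and, for $a\in G$,
\begin{equation}\label{eq:h2}
 \|[h_2,\hat f(a)]\|<\eps,\qquad\|[h_2,\hat\phi(a)]\|<\eps,\qquad
 \|(1-h_2)(1-g)\|<\eps.
\end{equation}
Here $1-g$ is regarded as an element of $\K(H_0)$. Since $h_1\tri h_2$, we have
$h_2-h_1=h_2(1-h_1)$ and $1-h_2=(1-h_2)(1-h_1)$. So \eqref{eq:stable} and
\eqref{eq:h2} give
\begin{equation}\label{eq:middle}
 (h_2-h_1)\hat\phi(a)\in_{3\eps}r\K(N)r,\qquad
 h_2(1-h_2)\hat\phi(a)\in_{2\eps}r\EE r.
\end{equation}
The approximants are $(h_2-h_1)\hat f(a)r$ and $h_2(1-h_2)\hat f(a)r$.

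\emph{Step 5: transport.}
Extend scalars from $D_0$ to $F$ and from $B_0$ to $Q$, leaving $c_0(\Gamma)$
unchanged. We mark the resulting modules and algebras of compact operators
with $\sharp$. In particular,
$\EE^\sharp=\K(\overline{(1-g)F})\oplus\bigoplus_\mu\K(H_\mu)\otimes1$ is
contained in $\K(N^\sharp)$.

The components $r_\mu\in\K(H_\mu)$ of $r$ have finite rank, and almost all of
them vanish. Let $K_\mu$ be the span of the ranges of $r_\mu$,
$\pi_\mu(1_A)r_\mu$ and $\pi_\mu(a)r_\mu$ for $a\in G$. Put
$$
 \MM_1=\overline{(1-g)Q}\oplus\bigoplus_{\mu,i}K_\mu\otimes s_{\mu,i}Q
 \subseteq\MM^\sharp.
$$
We define an isometric module map $U:\MM_1\to Q^n$, for some $n$, in three
parts.
\begin{itemize}
\item On $\overline{(1-g)Q}$ it is the inclusion in the first coordinate.
\item On the sum of the modules $\pi_\mu(1_A)K_\mu\otimes s_{\mu,i}Q$ it is
induced by the map $W$ of Lemma~\ref{lem:embed}, again into the first
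coordinate. Only labels $x_\mu\in X$ contribute, and the lemma applies by
\eqref{eq:P} and the definition of $\Sigma_x$.
\item On the remaining summands $A$ acts by zero. They are finitely many
modules $s_{\mu,i}Q$, and we include each in a coordinate of its own.
\end{itemize}
The first two ranges are orthogonal because $(1-g)\mathcal J=0$. For $a\in G$
and $\xi\in r\MM^\sharp$ we have
$$
 \|aU\xi-U\hat\phi(a)\xi\|\leq\eps\|\xi\|.
$$
Indeed, the first and third parts intertwine exactly. On the second part,
expand the inner product of $aW\xi-W\hat\phi(a)\xi$ with itself. Up to sign,
one of the four terms is $\langle\hat\phi(a)\xi,\hat\phi(a)\xi\rangle$, and the
other three are within $\eps^2\|\xi\|^2/3$ of it.

Let $\Lambda:\K(\MM_1)\to M_n(Q)$ be the homomorphism induced by $U$. As
$G=G^*$, for $a\in G$ and contractions $z\in r\K(\MM^\sharp)r$ we get
\begin{equation}\label{eq:intertwine}
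 \|a\Lambda(z)-\Lambda(\hat\phi(a)z)\|\leq\eps,\qquad
 \|\Lambda(z)a-\Lambda(z\hat\phi(a))\|\leq\eps.
\end{equation}
Consider the subalgebras $\Lambda(E_1)$ and $\Lambda(r\EE^\sharp r)$ of
$M_n(Q)=M_n(A)_\omega$, together with
$$
 C_0=\Lambda\big(v(\K\otimes C^\sharp)v^*\big),\qquad
 C_1=\Lambda\big(r\K(N^\sharp)r\big),\qquad C_2=M_n(F).
$$
The endomorphism algebra of a finitely generated projective module over
$F\oplus c_0(\Gamma)$ is the direct sum of a corner of a matrix algebra over
$F$ and a finite-dimensional algebra. Each of $C_0$, $C_1$ and
$\Lambda(r\EE^\sharp r)$ is conjugate to an algebra of this form by a partial
isometry over $Q$. So all five algebras are matricial, by
Lemma~\ref{lem:matricial}(a).

By construction, $\Lambda(E_1)\subseteq C_0\cap C_1$ and
$\Lambda(r\EE^\sharp r)\subseteq C_1$. With respect to \eqref{eq:M}, both $U$
and the elements of $\EE^\sharp$ are induced by maps of $F$-modules. Hence also
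$\Lambda(r\EE^\sharp r)\subseteq C_2$.

Take $\Lambda(h_1)$ and $\Lambda(h_2)$ as the two contractions. By
\eqref{eq:stable} and \eqref{eq:h2}--\eqref{eq:intertwine}, all the estimates
required of a chain, except the one involving $C_2$, hold with error less than
$5\eps$. For that one, write
$$
 (1-\Lambda(h_2))a=(1-\Lambda(h_2))ga+\Lambda\big((1-h_2)(1-g)\big)a.
$$
The first term lies in $M_n(F)$, and the second has norm less than $\eps$ by
\eqref{eq:h2}. By Lemma~\ref{lem:matricial}(b), a suitable coordinate is a
$(G,5\eps)$-chain in $M_n(A)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AH}]
The algebra $A$ has finite nuclear dimension \cite{WZ,ENST}. Its ideals are
inductive limits of type~I algebras, so they satisfy the UCT. The first
statement follows from Theorem~\ref{thm:main}.

Now let $A=\varinjlim A_n$ be an AH algebra of real rank zero, where each $A_n$
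is a finite direct sum of homogeneous algebras with connected spectra. For an
ideal $I$, let $I_n$ be the sum of the summands of $A_n$ that map into $I$.
The ideal $I$ is generated by projections, and a nonzero projection in a
summand is full there. Hence $I=\varinjlim I_n$. Therefore
$$
 0\to K_1(I)\to K_1(A)\to K_1(A/I)\to0
$$
is a limit of split exact sequences, and so is pure exact. If $K_1(A)$ is
torsion-free, then so is $K_1(A/I)$. For $I\subseteq J$, the map
$K_1(J/I)\to K_1(A/I)$ is a limit of injections. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
The algebra of a finite graph with Condition~(K) has real rank zero \cite{HS}
and finite nuclear dimension \cite{FS}. Its subquotients are Morita equivalent
to graph algebras, so they satisfy the UCT and have free $K_1$-groups
\cite{Rae}. A separable nuclear $\mathcal O_2$-stable algebra has finite
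nuclear dimension \cite{BGSW}. Its subquotients are $\mathcal O_2$-stable, and
hence $KK$-equivalent to zero. Theorem~\ref{thm:main} applies in both cases.
\end{proof}

\end{document}
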